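\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Unrecognizable orbits, test elements and retracts]
{Automorphic orbits, test elements\\ and retracts cannot be recognized}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\noindent{\bf Abstract.} Over an arbitrary field $K$ of characteristic zero we prove:
1) For $n\ge16$, no algorithm decides whether two elements of $K[x_1,\dots,x_n]$ lie in the same automorphic orbit, even if they are taken from one fixed one-parameter family;
2) For large $n$, this problem is already unsolvable for polynomials of degree three;
3) In polynomial and free associative algebras of large rank, no algorithm recognizes the test elements, or the elements of proper retracts.

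\section{\large Introduction and main results}

Throughout, $K$ is a field of characteristic zero and all homomorphisms of algebras are $K$-linear. The input of an algorithm always has rational coefficients, so our questions make sense for every $K$.

We write $A_n$ for either the polynomial algebra or the free associative algebra of rank $n$. The \emph{automorphic orbit} of $p\in A_n$ is the set of its images under $\Aut A_n$, and $p\sim q$ means that $p$ and $q$ have the same orbit. We call $p$ a \emph{test element} if automorphisms are the only endomorphisms that fix it. A \emph{proper retract} is the image of an idempotent endomorphism other than the identity. An element of a proper retract is never a test element.

For free groups these notions are effective. Whitehead \cite{Wh} gave an algorithm for the orbits. Turner \cite{T} showed that the test elements are exactly the elements outside all proper retracts, and Comerford \cite{Co} gave an algorithm to recognize them. The analogue of Whitehead's problem for polynomials is the \emph{automorphic equivalence problem}:

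\medskip
\noindent{\bf Problem 1.} Given $p,q\in K[x_1,\dots,x_n]$, decide whether $p\sim q$.
\medskip

For $n=2$ it was solved by Wightwick \cite{Wi} over $\mathbb C$, and by Makar-Limanov, Shpilrain and Yu \cite{MSY} over constructive algebraically closed fields. Drensky and Yu \cite{DY} solved it for the free associative algebra of rank two. In arbitrary rank, Shpilrain and Yu \cite{SY} ask how to tell whether two subvarieties of affine space are equivalent under an automorphism.

Some neighbouring questions are known to be undecidable. One is whether an affine variety embeds in another (Kanel-Belov and Chilikov \cite{KC}). Another is whether some automorphism of a variety maps a given point into a given subvariety (Poonen \cite{P1}). See also the survey \cite{P2}. Neither of these is a question about equality of two orbits.

Gong and Yu \cite{GY} proved the analogue of Turner's theorem for $A_2$, and raised the question of describing the test elements in higher rank. This leads to

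\medskip
\noindent{\bf Problem 2.} Given $p\in A_n$, decide whether $p$ is a test element, and whether $p$ lies in a proper retract.
\medskip

We show that both problems are unsolvable. If the coefficients of a polynomial $p$ depend polynomially on a parameter, then $p_s$ denotes its specialization at the value $s$. Degrees do not count the parameter.

\begin{theorem}\label{orbit}
There is a polynomial $p\in\Q[s][x_1,\dots,x_{16}]$ of degree at most $50$ with the following property. For every $K$ and every $n\ge16$, no algorithm decides, given $s\in\Q$, whether $p_s\sim p_1$ in $K[x_1,\dots,x_n]$.
\end{theorem}

The proof gives the same conclusion for equivalence of the hypersurfaces $p_s=0$ and $p_1=0$, and for stable equivalence, where any number of variables may be added. It also follows that, over an algebraically closed field, the least degree of an automorphism taking $p$ to $q$ is not bounded by any function of $n$, $\deg p$ and $\deg q$. Indeed, such a bound would reduce the question in Theorem \ref{orbit} to elimination theory.

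\begin{theorem}\label{cubic}
For every sufficiently large $n$ there is $h\in\Q[s][x_1,\dots,x_n]$ of degree at most three such that, for every $K$, no algorithm decides, given $s\in\Q$, whether $h_s\sim h_1$ in $K[x_1,\dots,x_n]$.
\end{theorem}

The degree cannot be lowered. If $K$ is algebraically closed, a nonconstant polynomial of degree at most two is equivalent to $x_1$ or to $x_1^2+\dots+x_r^2+c$. These forms are computable, and they are distinguished by the dimension of the critical locus and by the critical value.

\begin{corollary}\label{conj}
For $n\ge17$ the conjugacy problem in $\Aut K[x_1,\dots,x_n]$ is unsolvable, even for elementary automorphisms.
\end{corollary}

\begin{theorem}\label{test}
Let $n$ be sufficiently large, and let $A_n$ be polynomial or free associative. There are a non-recursive set $S\subset\N$ and a computable sequence of elements $e_s\in A_n$, $s\in\N$, with integer coefficients, such that:

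{\rm 1)} if $s\in S$, then $e_s$ lies in a proper retract of $A_n$;

{\rm 2)} if $s\notin S$, then the identity is the only endomorphism fixing $e_s$.

\noindent Hence no algorithm recognizes the test elements of $A_n$, and none recognizes the elements of proper retracts.
\end{theorem}

The first three statements rest on the following result, which turns the word problem of a group into an orbit problem. Put
$$a=\begin{pmatrix}1&3\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\3&1\end{pmatrix}.$$
These matrices freely generate a group $F$, which acts on the projective line by fractional linear transformations.

\begin{theorem}\label{key}
Let $N$ be the normal closure of $r_1,\dots,r_m$ in $F$, where $m\ge1$. There is $p\in\Q[s][x_1,\dots,x_{m+4}]$ of degree at most $3m+14$ such that for every $K$, every $n\ge m+4$ and every $s\in K$ the polynomial $p_s$ is squarefree and the following are equivalent:

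{\rm 1)} $p_s\sim p_1$ in $K[x_1,\dots,x_n]$;

{\rm 2)} $p_s\sim cp_1$ in $K[x_1,\dots,x_n]$ for some $c\in K^*$;

{\rm 3)} $s=g\cdot1$ for some $g\in N$.
\end{theorem}

The idea is to use a family of Markoff--Hurwitz polynomials with an extra variable $t$. Its symmetry group is found by a degree estimate. On the fibres $t=0$ and $t=1$ this group acts linearly, in a way that we can prescribe. A change of variables that degenerates at these two fibres then records a linear subspace of each.

We do not settle Problem 1 for $3\le n\le15$. Nor does the method say anything about the orbit of $x_1$, that is, about recognizing coordinates.

\section{\large Proofs}

We use two known results. The first is Borisov's group with twelve relators \cite{Bo}, combined with the embedding theorem of Higman, Neumann and Neumann \cite{HNN}, which reduces the number of generators to two without changing the number of relators. See also \cite{BMV}.

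\begin{lemma}\label{borisov}
Some group with two generators and twelve defining relators has unsolvable word problem.
\end{lemma}

Part 1) of the next lemma is due to Matiyasevich \cite{Ma}, and part 2) to Denef \cite{De}.

\begin{lemma}\label{denef}
{\rm 1)} There is $E\in\Z[s,z_1,\dots,z_l]$ such that the set $S$ of those $s\in\N$ for which $E(s,z)=0$ has a solution in $\Z^l$ is not recursive.

{\rm 2)} As $(X,Y)$ runs over the solutions of $X^2-(t^2-1)Y^2=1$ in $K[t]$, the value $Y(1)$ runs over exactly the integers.
\end{lemma}

\begin{lemma}\label{pingpong}
Every nonempty reduced word in $a,b$ moves the point $1$. Moreover, $g\cdot1\in\Q$ for all $g\in F$.
\end{lemma}

\begin{proof}
For $j\ne0$, the map $a^j$ sends $\{|z|\le1\}$ into $\{|z|\ge2\}$, and $b^j$ sends $\{|z|\ge1\}$ into $\{|z|\le1/2\}$. So a nonempty reduced word sends $1$ to a point with $|z|\ge2$ or $|z|\le1/2$. Since $g$ is the identity matrix modulo $3$, the second entry of $g(1,1)^T$ is nonzero.
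\end{proof}

Let $L$ be a field of characteristic zero and let $k\ge4$. Consider
\begin{equation}\label{H}
H=\sum_{i=1}^kx_i^2+\sum_{i<j}c_{ij}x_ix_j+c\,x_1\cdots x_k,
\end{equation}
where $c,c_{ij}\in L^*$ and $c_{ij}\ne\pm c_{i'j'}$ for distinct pairs of indices. Put $c_{ji}=c_{ij}$. Let $\sigma_i$ be the polynomial map that keeps $x_j$ for $j\ne i$ and replaces $x_i$ by
$$x_i-\frac{\partial H}{\partial x_i}=-x_i-\sum_{j\ne i}c_{ij}x_j-c\prod_{j\ne i}x_j .$$
It interchanges the two roots of a quadratic equation in $x_i$, so it is an involution preserving $H$. The group $\Gamma=\langle\sigma_1,\dots,\sigma_k\rangle$ acts on $k$-tuples of elements of any commutative $L$-algebra.

The next lemma adapts the results of Horowitz \cite{Ho} and of Hu, Tan and Zhang \cite{HTZ}, which concern automorphisms in the case $c_{ij}=0$.

\begin{lemma}\label{descent}
{\rm 1)} The polynomial $1+H$ is irreducible.

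{\rm 2)} Let $f=(f_1,\dots,f_k)$ consist of algebraically independent elements of $L[x_1,\dots,x_{k'}]$, where $k'\ge k$, and put $x=(x_1,\dots,x_k)$. If $H(f)=H(x)$, then $f=\gamma(\pm x)$ for some $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
1) The polynomial is monic of degree two in $x_1$. If it were equal to $(x_1+g)(x_1+g')$, then $gg'$ would have degree $2$ and $g+g'$ would have degree $k-1\ge3$, which is impossible.

2) Every tuple in the $\Gamma$-orbit of $f$ satisfies the same hypotheses. So we may assume that $\sum_jd_j$ is minimal in the orbit, where $d_j=\deg f_j\ge1$. Choose $i$ with $d_i$ maximal, and put $d=\max_{j\ne i}d_j$. Let $f_i'$ be the $i$-th entry of $\sigma_i(f)$ and let $d_i'$ be its degree. By minimality $d_i'\ge d_i$. Vieta's formulas give
\begin{align*}
f_i+f_i'&=-\sum_{j\ne i}c_{ij}f_j-c\prod_{j\ne i}f_j,\\
f_if_i'&=H(f_1,\dots,f_{i-1},0,f_{i+1},\dots,f_k)-H(x).
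\end{align*}
The first formula shows that $d_i'\ge\sum_{j\ne i}d_j$. The second shows that $d_i+d_i'\le\max(2d,k)$. Hence $\sum_jd_j\le\max(2d,k)$. But $\sum_jd_j>2d$, so $\sum_jd_j\le k$ and all $d_j=1$.

Now compare homogeneous components in $H(f)=H(x)$. In degree $k$, unique factorization gives $f_j=\beta_jx_{\theta(j)}+\delta_j$, where $\theta$ is a permutation, $\beta_j\in L^*$ and $\delta_j\in L$. In degree $k-1\ge3$ we get $\delta_j=0$. In degree two we get $\beta_j^2=1$ and $\beta_i\beta_jc_{ij}=c_{\theta(i)\theta(j)}$. By the assumption on the $c_{ij}$, the permutation $\theta$ fixes every unordered pair. So $\theta$ is trivial, and all $\beta_j$ are equal.
\end{proof}

We now fix $r_1,\dots,r_m$ and $N$ as in Theorem \ref{key}, and choose the coefficients of $H$. Following Mihailova \cite{Mi}, consider
$$\mathcal M=\{(g_0,g_1)\in F\times F:\ g_0g_1^{-1}\in N\}.$$
This group is generated by $(a,a)$, $(b,b)$ and the pairs $(r_j,1)$. Indeed, the first two generate the diagonal, and the conjugates of the $(r_j,1)$ by the diagonal generate $N\times1$.

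The matrices $1,a,b$ span the space of $2\times2$ matrices with equal diagonal entries. Since $F$ is Zariski dense in the irreducible variety $SL_2$, there is $u\in F$ such that neither $u$ nor $r_1u$ lies in that space. Put $k=m+3$, and denote the pairs
$$(1,1),\ (a,a),\ (b,b),\ (r_1u,u),\ (r_2,1),\ \dots,\ (r_m,1)$$
by $(v_{0i},v_{1i})$, $i=1,\dots,k$. They generate $\mathcal M$. For $\epsilon=0,1$ the linear map
$$\lambda_\epsilon:\Q^k\to M_2(\Q),\qquad\lambda_\epsilon(x)=\sum_ix_iv_{\epsilon i},$$
is surjective. Let $q_\epsilon(x)=\det\lambda_\epsilon(x)$, and define
$$H=(1-t)q_0+tq_1+t(t-1)\Big(\sum_{i<j}(2^i+2^j)x_ix_j+x_1\cdots x_k\Big).$$
This has the form \eqref{H} over $L=K(t)$: each $v_{\epsilon i}$ has determinant $1$, and the coefficients of $t^2$ in the $c_{ij}$ are distinct positive integers. Every $\gamma\in\Gamma$ has coefficients in $\Z[t]$. Its specializations at $t=0$ and $t=1$ are invertible linear maps, which we denote by $\gamma_0$ and $\gamma_1$.

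For $s\in K$ let $\Pi(s)\subset M_2(K)$ be the plane of matrices whose columns are multiples of $(s,1)^T$. Put $U_\epsilon(s)=\lambda_\epsilon^{-1}(\Pi(s))$. This subspace has codimension two in $K^k$, and $q_\epsilon$ vanishes on it.

\begin{lemma}\label{linear}
Let $s\in K$. There is $\gamma\in\Gamma$ with
$$\gamma_0U_0(1)=U_0(s),\qquad\gamma_1U_1(1)=U_1(1)$$
if and only if $s=g\cdot1$ for some $g\in N$.
\end{lemma}

\begin{proof}
Let $\langle X,Y\rangle=\det(X+Y)-\det X-\det Y$. The matrix $X\adj Y+Y\adj X$ is the scalar $\langle X,Y\rangle$. Hence, if $\det v=1$,
$$X-\langle X,v\rangle v=-v\,(\adj X)\,v.$$
For $X=\lambda_\epsilon(x)$ we have $\partial q_\epsilon/\partial x_i=\langle X,v_{\epsilon i}\rangle$. So $(\sigma_i)_\epsilon$ induces, through $\lambda_\epsilon$, the map $X\mapsto-v_{\epsilon i}(\adj X)v_{\epsilon i}$. Consequently $(\sigma_i\sigma_j)_\epsilon$ induces
$$X\mapsto v_{\epsilon i}v_{\epsilon j}^{-1}\,X\,v_{\epsilon j}^{-1}v_{\epsilon i}.$$

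A word of odd length in the $\sigma_i$ therefore induces a map $X\mapsto\pm g(\adj X)g'$ with $g,g'\in F$. The matrices in the image of $\Pi(1)$ under such a map all kill the vector $g'^{-1}(1,1)^T$. The matrices in $\Pi(s)$ have no common kernel. So words of odd length never satisfy the condition of the lemma.

A word of even length induces maps $X\mapsto g_\epsilon Xg_\epsilon'$ for $\epsilon=0,1$, and so takes $U_\epsilon(1)$ to $U_\epsilon(g_\epsilon\cdot1)$. The pairs $(g_0,g_1)$ that occur are the products of the pairs $(v_{0i}v_{0j}^{-1},v_{1i}v_{1j}^{-1})$. Since $(v_{01},v_{11})=(1,1)$, these products are exactly the elements of $\mathcal M$. Thus $\gamma$ exists if and only if some $(g_0,g_1)\in\mathcal M$ satisfies $g_0\cdot1=s$ and $g_1\cdot1=1$. By Lemma \ref{pingpong} the second equality means $g_1=1$, and then $(g_0,g_1)\in\mathcal M$ means $g_0\in N$.
\end{proof}

Choose a $\Q$-linear right inverse $\iota_\epsilon$ of $\lambda_\epsilon$, and define $k\times k$ matrices $C_\epsilon(s)$ by
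$$C_\epsilon(s)x=\iota_\epsilon\left(\begin{pmatrix}1&-s\\0&0\end{pmatrix}\lambda_\epsilon(x)\right).$$
Then $C_\epsilon(s)$ is an idempotent with kernel $U_\epsilon(s)$, and its entries are polynomials in $s$ over $\Q$. Put
$$M_s=\big(I-(1-t)C_0(s)\big)\big(I-tC_1(1)\big).$$
At $t=0$ this is a projection onto $U_0(s)$, and at $t=1$ it is a projection onto $U_1(1)$. Over $K(t)$ it is invertible, with
\begin{equation}\label{inverse}
M_s^{-1}=\Big(I+\frac t{1-t}\,C_1(1)\Big)\Big(I+\frac{1-t}t\,C_0(s)\Big).
\end{equation}

\begin{lemma}\label{lattice}
Let $R$ be a polynomial algebra over $K[t]$ and let $f\in R^k$. Then $f\in M_sR^k$ if and only if
$$C_0(s)f\equiv0\pmod t,\qquad C_1(1)f\equiv0\pmod{t-1}.$$
\end{lemma}

\begin{proof}
The congruences are necessary, as one sees by putting $t=0$ and $t=1$. Conversely, the first one shows that $f'=f+\frac{1-t}tC_0(s)f$ lies in $R^k$ and that $f'\equiv f\pmod{t-1}$. By the second one, $f'+\frac t{1-t}C_1(1)f'\in R^k$. By \eqref{inverse} this vector is $M_s^{-1}f$.
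\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{key}.}
\medskip

Rename the first $m+4=k+1$ variables as $t,y_1,\dots,y_k$, and let $R$ be the whole polynomial algebra of rank $n$. Write $y=(y_1,\dots,y_k)^T$ and define
$$Q_s=1+H(M_sy),\qquad p_s=t(t-1)(t-3)\,Q_s.$$
The entries of $M_sy$ have degree at most three, so $\deg p_s\le3k+5=3m+14$.

By Lemma \ref{descent}, $Q_s$ is irreducible over $K(t)$. It has no nonconstant factor in $K[t]$, since it equals $1$ at $y=0$. So $Q_s$ is irreducible in $R$, and $p_s$ is squarefree. Since $q_0$ vanishes on $U_0(s)$, we also have
\begin{equation}\label{one}
Q_s\equiv1\pmod t.
\end{equation}

\smallskip
3) $\Rightarrow$ 1). Take $\gamma$ as in Lemma \ref{linear}. Modulo $t$, the tuple $\gamma(M_1y)$ equals $\gamma_0(I-C_0(1))y$, which is killed by $C_0(s)$. In the same way it is killed by $C_1(1)$ modulo $t-1$. By Lemma \ref{lattice}, the entries of $M_s^{-1}\gamma(M_1y)$ lie in $K[t,y]$. By symmetry, so do the entries of $M_1^{-1}\gamma^{-1}(M_sy)$.

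These two polynomial maps are mutually inverse over $K(t)$, hence over $K[t]$. So there is an automorphism $\alpha$ of $R$ with
$$\alpha(y)=M_s^{-1}\gamma(M_1y)$$
that fixes $t$ and all the remaining variables. Now
$$\alpha(Q_s)=1+H(\gamma(M_1y))=1+H(M_1y)=Q_1,$$
and therefore $\alpha(p_s)=p_1$.

\smallskip
1) $\Rightarrow$ 2) is trivial.

\smallskip
2) $\Rightarrow$ 3). Let $\alpha\in\Aut R$ satisfy $\alpha(p_s)=cp_1$. Up to order and scalar factors, the irreducible polynomials
$$\alpha(t),\quad\alpha(t)-1,\quad\alpha(t)-3,\quad\alpha(Q_s)$$
are $t$, $t-1$, $t-3$ and $Q_1$. At least two of the first three lie in $K[t]$, so all three do. Thus $\alpha(t)$ is an affine function of $t$ that permutes $\{0,1,3\}$, which forces $\alpha(t)=t$. Then $\alpha(Q_s)$ is a scalar multiple of $Q_1$, and \eqref{one} gives $\alpha(Q_s)=Q_1$.

Put $x=M_1y$ and $f=M_s\alpha(y)$, so that $H(f)=H(x)$. Over $K(t)$ the entries of $x$ can replace $y_1,\dots,y_k$ as variables, and the entries of $f$ are algebraically independent. By Lemma \ref{descent}, $f=\gamma(\pm x)$ for some $\gamma\in\Gamma$. This is an equality in $R^k$. Reducing it modulo $t$ and applying Lemma \ref{lattice}, we get
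$$C_0(s)\,\gamma_0\,(I-C_0(1))\,y=0.$$
Hence $\gamma_0U_0(1)\subseteq U_0(s)$, with equality because the dimensions agree. Reduction modulo $t-1$ gives $\gamma_1U_1(1)=U_1(1)$ in the same way. Lemma \ref{linear} now yields 3). $\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{orbit}.}
\medskip

Apply Theorem \ref{key} to the presentation of Lemma \ref{borisov}. Here $m=12$, so $p$ has $16$ variables and degree at most $50$. Given a word $w$ in $a,b$, compute the rational number $s=w\cdot1$. By Theorem \ref{key} and Lemma \ref{pingpong}, $p_s\sim p_1$ if and only if $w\in N$. An algorithm for the first question would therefore solve the word problem in $F/N$. $\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{cubic}.}
\medskip

Let $p$ be as in Theorem \ref{orbit}, let $B=K[x_1,\dots,x_{16}]$, and let $z$ be a new variable. We lower the degree of $z^2p$ in the manner of \cite{BCW}.

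Suppose that a polynomial $f$ over $\Q[s]$ has a term $\beta m_1m_2$ of degree $d\ge4$, where $\beta\in\Q[s]$ and $m_1,m_2$ are monomials with $\deg m_1=2$. Take two new variables $u,v$. The automorphism $u\mapsto u+\beta m_1$, $v\mapsto v-m_2$ takes $f+uv$ to
$$(f-\beta m_1m_2)+uv+\beta m_1v-um_2.$$
The chosen term has been replaced by terms of degrees $2$, $3$ and $d-1$. After finitely many steps, and after adding squares of further variables $w_j$ to reach rank $n$, we obtain $h$ of degree at most three such that
$$h_s\sim z^2p_s+\sum_iu_iv_i+\sum_jw_j^2\qquad\text{for all }s\in\Q.$$
If $p_s\sim p_1$ in $B$, then clearly $h_s\sim h_1$.

Conversely, suppose that $h_s\sim h_1$. By the chain rule, equivalent polynomials have isomorphic Jacobian algebras, the Jacobian algebra being the quotient by the ideal of all partial derivatives. The Jacobian algebra of $h_s$ is isomorphic to
$$J_s=B[z]\Big/\Big(zp_s,\ z^2\frac{\partial p_s}{\partial x_1},\ \dots,\ z^2\frac{\partial p_s}{\partial x_{16}}\Big).$$
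The ideal $\mathfrak p_s=zJ_s$ is prime, and
$$J_s/\mathfrak p_s=B,\qquad\mathfrak p_s/\mathfrak p_s^2\cong B/p_sB.$$
A prime not containing $z$ contains $p_s$ and all its partial derivatives. Since $p_s$ is squarefree, the quotient by such a prime has dimension at most $15$. So $\mathfrak p_s$ is the only prime of $J_s$ whose quotient has dimension $16$.

An isomorphism $J_s\to J_1$ therefore maps $\mathfrak p_s$ onto $\mathfrak p_1$. It induces an automorphism of $B$ that maps the annihilator $p_sB$ of $\mathfrak p_s/\mathfrak p_s^2$ onto $p_1B$. By Theorem \ref{key}, $p_s\sim p_1$. Hence $h_s\sim h_1$ if and only if $p_s\sim p_1$, and Theorem \ref{orbit} applies. $\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{conj}.}
\medskip

Let $\tau_s$ be the elementary automorphism $x_{17}\mapsto x_{17}+p_s$. If an automorphism of $K[x_1,\dots,x_{16}]$ takes $p_s$ to $p_1$, then its extension fixing the other variables conjugates $\tau_s$ to $\tau_1$. Conversely, the differences $\tau_s(f)-f$ generate the principal ideal $(p_s)$. So an automorphism conjugating $\tau_s$ to $\tau_1$ takes $p_s$ to a nonzero scalar multiple of $p_1$. By Theorem \ref{key}, $\tau_s$ is conjugate to $\tau_1$ exactly when $p_s\sim p_1$, and Theorem \ref{orbit} applies. $\Box$

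\medskip

We turn to test elements. Let $E$ and $S$ be as in Lemma \ref{denef}, and fix $s\in\N$. In the unknowns $Z,X_1,Y_1,\dots,X_l,Y_l,V$ put
\begin{gather*}
f_0=Z,\qquad f_i=X_i^2-(t^2-1)Y_i^2-1\quad(1\le i\le l),\\
f_{l+1}=E(s,Y_1,\dots,Y_l)-(t-1)V.
\end{gather*}
Rename the unknowns as $x_1,\dots,x_\mu$, with $x_1=Z$. With $d=l+2$, define
$$\Psi=\sum_{i=0}^{d-1}t^if_i^{\,d},\qquad D_0=1+t\Psi,\qquad D_j=1+t\Psi x_j\quad(1\le j\le\mu).$$

\begin{lemma}\label{psi}
{\rm 1)} $\Psi$ has a zero in $K[t]^\mu$ if and only if $s\in S$.

{\rm 2)} Each of $x_1,\dots,x_\mu$ occurs in $\Psi$.

{\rm 3)} $D_0,\dots,D_\mu$ are irreducible in $K[t,x_1,\dots,x_\mu]$.
\end{lemma}

\begin{proof}
In a polynomial algebra over $K[t]$, a sum $\sum_{i<d}t^ig_i^{\,d}$ vanishes only if all $g_i$ vanish, because its nonzero terms have distinct $t$-adic orders.

1) By this remark, the zeros of $\Psi$ are the common zeros of the $f_i$. The equation $f_{l+1}=0$ can be solved for $V$ exactly when $E(s,Y_1(1),\dots,Y_l(1))=0$. Now apply Lemma \ref{denef}.

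2) Each $x_j$ occurs in some $f_i$. The remark shows that the leading terms in $x_j$ do not cancel.

3) We have $\Psi=x_1^d+t\Psi'$, where $\Psi'$ does not involve $x_1$. View $D_j$ as a polynomial in $x_1$. Its leading coefficient is $t$ or $tx_j$, and this is coprime to its constant term. All its coefficients other than the constant term are divisible by $t$, and the leading one is not divisible by $t^2$. Eisenstein's criterion, applied to the reversed polynomial, gives the claim.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{test}.}
\medskip

Let $n\ge3\mu+3$. Name the generators of $A_n$
$$t,\quad x_1,\dots,x_\mu,\quad y_0,\dots,y_\mu,\quad y_0',\dots,y_\mu',$$
and call the others, if any, \emph{spare}. In the free associative case, lift $\Psi$ by writing each of its monomials as a word, and define the $D_j$ by the same formulas as before.

Let $u_1,\dots,u_\kappa$ be the list consisting of $t$, the spare generators, and all the products $y_jD_j$ and $y_j'D_j$. Let $w_1,\dots,w_{2\kappa}$ be the list of all the elements $u_i+1$ and $u_i+2$. Define
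$$e_s=w_1^{2\kappa+1}w_2^{2\kappa+2}\cdots w_{2\kappa}^{4\kappa}.$$

Suppose that $s\in S$, and let $(\xi_1,\dots,\xi_\mu)\in K[t]^\mu$ be a zero of $\Psi$. Define an endomorphism $\pi$ that fixes $t$ and the spare generators by
$$\pi(x_j)=\xi_j,\qquad\pi(y_j)=y_jD_j,\qquad\pi(y_j')=y_j'D_j.$$
The elements $t,\xi_1,\dots,\xi_\mu$ commute, so $\pi(\Psi)=0$ and $\pi(D_j)=1$. It follows that $\pi$ fixes every $u_i$, and that $\pi^2=\pi$. Since $\Psi\ne0$, the image of $\pi$ is a proper retract, and it contains $e_s$.

Now suppose that $s\notin S$, and let $\phi$ be an endomorphism with $\phi(e_s)=e_s$.

\medskip
\noindent{\bf 1. Polynomial case.}
\medskip

The $w_i$ are irreducible and pairwise non-proportional. Each $\phi(w_i)$ divides $e_s$, so it is a scalar multiple of a product of the $w_j$. Let $n_{ij}$ be the multiplicity of $w_j$ in $\phi(w_i)$. Then
$$2\kappa+j=\sum_i(2\kappa+i)\,n_{ij}.$$
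A sum of two or more of the exponents exceeds $4\kappa$. Hence $n_{jj}=1$ and $n_{ij}=0$ for $i\ne j$, so $\phi(w_i)\in K^*w_i$. Since $\phi$ multiplies both $u_i+1$ and $u_i+2$ by scalars, it fixes $u_i$. In particular $\phi(t)=t$.

Next, $\phi(D_j)$ divides both $y_jD_j$ and $y_j'D_j$, so it divides the irreducible polynomial $D_j$. Also $\phi(D_j)\equiv1\pmod t$. Hence $\phi(D_j)$ is either $1$ or $D_j$.

If $\phi(D_0)=1$, then $\phi(\Psi)=0$. Setting all variables except $t$ equal to zero in $\phi(x_1),\dots,\phi(x_\mu)$, we obtain a zero of $\Psi$ in $K[t]^\mu$. This contradicts Lemma \ref{psi}. Therefore $\phi(\Psi)=\Psi$.

For $j\ge1$ it follows that $\phi(x_j)$ is either $0$ or $x_j$. The value $0$ is impossible, because $x_j$ occurs in $\Psi=\phi(\Psi)$. So $\phi$ fixes all $x_j$. It then fixes all $D_j$, and hence all $y_j$ and $y_j'$. Thus $\phi$ is the identity.

\medskip
\noindent{\bf 2. Noncommutative case.}
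\medskip

Denote abelianization by a bar. By Case 1, $\phi$ induces the identity on the polynomial algebra. Hence $\deg\phi(g)\ge\deg\bar g$ whenever $\bar g\ne0$. By the choice of the lift, each of the generators and each of the elements $\Psi$, $D_j$, $w_i$ satisfies $\deg g=\deg\bar g$. So $\phi$ does not decrease the degree of any of them.

Degree is additive on products. Therefore, if $\phi$ preserves the degree of a product of such elements, it preserves the degree of each factor. Apply this first to $e_s$, then to the products $y_jD_j$ and $y_j'D_j$, and then to $t\Psi x_j=D_j-1$. We find that $\phi$ takes every generator to an element of degree one. Abelianization is injective on elements of degree at most one, so $\phi$ is the identity.

\medskip

In both cases, $e_s$ lies in a proper retract exactly when $s\in S$, and it is a test element exactly when $s\notin S$. Since $S$ is not recursive, neither property can be recognized by an algorithm. $\Box$

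\section{\large Acknowledgements}

Several ideas above are borrowed. The descent in Lemma \ref{descent} goes back to Markoff and Hurwitz, and it is applied to polynomial automorphisms in \cite{Ho,HTZ}. Mihailova's subgroup is a standard source of unsolvable orbit problems for matrix groups; see \cite{BMV}. The use of marked tangent data at an invariant locus to cut down a discrete automorphism group was suggested by Lesieutre's construction \cite{Le}. The substitution $x=M_sy$ is an affine modification in the sense of Kaliman and Zaidenberg \cite{KZ}. The encoding of integers by the Pell equation is Denef's \cite{De}. Polynomials whose images determine an endomorphism were studied by Jelonek \cite{Je}.

\end{document}
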